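# Partial Regularity and Rectifiability for Blow-up Surfaces of Semilinear Wave Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the blow-up surface $t=T(x)$ of an arbitrary solution of $\partial_t^2u-\Delta u=|u|^{p-1}u$ in dimension $n\ge2$, for $1<p<1+\frac4{n-1}$. No assumption of sign, symmetry or smallness is made. We prove that outside a closed set $S$ with $\dim S\le n-1$ the surface is $C^{1,\beta}$ and spacelike, and the blow-up is of ODE type. In particular, the characteristic points have dimension at most $n-1$. The noncharacteristic part of $S$ is smaller. It is $(n-2)$-rectifiable, and its uniformly noncharacteristic pieces have locally finite $(n-2)$-dimensional Minkowski content. Both dimensions are sharp. The proofs carry the method of Naber and Valtorta over to a hyperbolic equation. They use an $L^2$-best approximation theorem for the Antonini–Merle energy, and a covering argument in Lorentz frames that change with the scale.

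## 1. Introduction

Let $u$ be a real solution of
$$\partial_t^2u-\Delta u=f(u)\equiv|u|^{p-1}u,\qquad n\ge2,\quad 1<p<1+\tfrac4{n-1},\tag{1.1}$$
with data in $H^1_{loc}\times L^2_{loc}(\mathbb R^n)$ at $t=0$. By finite speed of propagation, $u$ has a maximal domain $\mathcal D=\{0\le t<T(x)\}$. We assume that $u$ is not global. Then $T$ is finite, positive and $1$-Lipschitz, and its graph $\Gamma$ is the *blow-up surface*. A point $x_0$ is *noncharacteristic* if for some $0<\delta<1$
$$T(x)\ge T(x_0)-\delta|x-x_0|\quad\text{for all }x,\tag{1.2}$$
and *characteristic* otherwise. The model solutions are the Lorentz boosts of the ODE solution:
$$U_d(t,x)=\kappa\frac{(1-|d|^2)^{\gamma/2}}{(d\cdot x-t)^{\gamma}},\qquad |d|<1,\quad\gamma=\frac2{p-1},\quad\kappa^{p-1}=\gamma(\gamma+1).$$

The regularity problem for $\Gamma$ goes back to Caffarelli and Friedman [CF]. They proved that $T$ is $C^1$ for $n\le3$, under positivity and monotonicity conditions on the data. For $n=1$ and general data the problem was solved by Merle and Zaag [MZ3, MZ4, MZ5, MZ6]. In that case characteristic points exist and are isolated, and away from them $T$ is $C^1$ and $u$ is asymptotic to some $\pm U_d$. Radial solutions behave in the same way away from the origin [MZ7].

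For general solutions with $n\ge2$, the blow-up rate at noncharacteristic points is known [MZ1, MZ2]. The noncharacteristic points with profile $\pm U_d$ form an open set on which $T$ is $C^1$ [MZ8, MZ9]. There are also constructions, including solutions with prescribed spacelike blow-up surface [CMZ] and a solution with a pyramidal one [MZ10]. The one-dimensional theory rests on a classification of self-similar solutions, and none is available when $n\ge2$. To our knowledge it was open whether a general solution has even one point of ODE type, and whether the characteristic points can fill an open set.

We settle both questions by a partial regularity theorem with the optimal dimension bound.

**Definition 1.1.**

1. A point of $\mathbb R^n$ is *regular* if it has a neighborhood in which $T$ is $C^{1,\beta}$ for some $\beta>0$, $|\nabla T|<1$, and for every $x$ in the neighborhood
$$r^\gamma u\big((T(x),x)+r\,\cdot\big)\to\pm U_{\nabla T(x)}\quad\text{as }r\to0,$$
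in $H^1_{loc}$ of the open backward light cone.
2. The *singular set* $S$ is the complement of the set of regular points.
3. For $0<\delta<1$, $S_\delta$ is the set of $x_0\in S$ which satisfy (1.2).

The sets $S$ and $S_\delta$ are closed.

### 1.1. Results for General Blow-up Surfaces

**Theorem 1.2 (Partial Regularity).** *For every nonglobal solution of (1.1) we have $|T(x)-T(y)|<|x-y|$ whenever $x\ne y$, and*
$$\dim_HS\le n-1 .$$

*Remark.* By the first assertion and compactness, regular points are noncharacteristic. Thus the characteristic points lie in a closed set of dimension at most $n-1$.

### 1.2. Results for Noncharacteristic Points

**Theorem 1.3 (Structure of the Noncharacteristic Singular Set).** *For every $0<\delta<1$ the set $S_\delta$ is $(n-2)$-rectifiable. For every $R$ there is $C=C(u,R,\delta)$ such that*
$$\operatorname{Vol}\big(B_r(S_\delta\cap B_R)\big)\le Cr^2,\qquad 0<r<1 .$$
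*In particular, the set of all noncharacteristic singular points is $(n-2)$-rectifiable.*

*Remark.* Section 7 shows that both dimensions are attained. We do not prove that the characteristic set is rectifiable, or that it has locally finite $\mathcal H^{n-1}$ measure.

### 1.3. Outline of Proofs and Techniques

The guiding idea is that of Naber and Valtorta [NV]. The drop of a monotone energy bounds the squared distance of the singular points from a plane. The drops are summable over scales, so a Reifenberg theorem gives measure bounds and rectifiability. Tangent objects need not be classified or shown to be unique, which is what makes the method suitable here.

Our monotone quantity is the energy of Antonini and Merle [AM]. Its drop at a vertex $X$ is a weighted $L^2$ norm of
$$\mathcal S_Xu(Y)=(Y-X)\cdot\partial u(Y)+\gamma u(Y),$$
where $\partial$ is the space-time gradient. The identity
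$$\mathcal S_Xu-\mathcal S_{X'}u=(X'-X)\cdot\partial u\tag{1.3}$$
leads to the best approximation theorem of Section 4. Three difficulties have no elliptic counterpart.

First, $\Gamma$ might contain a Cauchy horizon, on which no energy concentrates. We exclude this in Section 3.

Second, the energy sees only the inside of a light cone, while nearby points of $\Gamma$ lie outside it. In Section 5.1 we extend the symmetries of a limit across the cone, by a uniqueness argument starting from $t=-\infty$.

Third, at a characteristic point the energy escapes to the light cone, and ordinary blow-ups may vanish. We view the solution as a damped wave on hyperbolic space, and blow up in the rest frame of one of its solitons. If that soliton is of ODE type, there must be a second one far away, and it removes one more direction. The frames drift slowly enough not to change the dimension. This is Section 5.2.

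Several ingredients are adapted from earlier work. The a priori bounds follow [MZ1, MZ2], and for $n=1$ the picture of separating solitons is that of [MZ3, MZ5]. Theorem 3.2 is a variant of the stability results of [MZ8, MZ9], proved here in the form we need. Cone splitting is used as in [CN], and the coverings in Sections 4 and 5.1 follow [NV].

## 2. Preliminaries

We write $\langle\cdot,\cdot\rangle$ for the Minkowski product of signature $(-,+,\dots,+)$ on $\mathbb R^{1+n}$. Balls and norms in $\mathbb R^{1+n}$ are Euclidean, and Lorentz maps preserve the time orientation. Let $\mathcal C=\{t<-|x|\}$, and let $\tau(Y)=\sqrt{-\langle Y,Y\rangle}$ on $\mathcal C$. Put
$$\alpha=\gamma-\tfrac{n-1}2,\qquad m=\gamma(\gamma+1-n),\qquad q=\tfrac{2(n+1)}{n-1},\qquad c_p=\tfrac12-\tfrac1{p+1},\qquad k=n-2 .$$
The restriction on $p$ says that $\alpha>0$, or equivalently that $p+1<q$.

We fix $R$ throughout. All vertices $X=(t_X,x_X)\in\overline{\mathcal D}$ have $|x_X|\le R+1$ and $t_X\ge T(x_X)/2$. All scales are below a fixed small $r_*=e^{-s_*}<1$. Constants may depend on $u$ and $R$ unless we say otherwise.

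### 2.1. The Maximal Solution and Monotonicity

We use two standard consequences of the local theory [GV, MZ2]. The pair $(u,\partial_tu)$ is, locally in $\mathcal D$, continuous in time with values in $H^1\times L^2$. There is also $\epsilon(n,p)>0$ such that, if $\{t_1\}\times\overline B_r(x_1)\subset\mathcal D$, then
$$r^{2\alpha+1}\int_{B_r(x_1)}\big(|\partial u|^2+r^{-2}u^2\big)(t_1)\,dx\le\epsilon\quad\Longrightarrow\quad T(x_1)\ge t_1+r .\tag{2.1}$$

Call $X$ *clean* if $X+\overline{\mathcal C}$ meets $\Gamma$ at most in $X$. Points of $\mathcal D$ and noncharacteristic points of $\Gamma$ are clean. For $|y|<1$ set $w(y,s)=e^{-\gamma s}u(t_X-e^{-s},x_X+e^{-s}y)$ and
$$E_X(s)=\int_{B_1}\Big(\frac{w_s^2+|\nabla w|^2-(y\cdot\nabla w)^2+\gamma(\gamma+1)w^2}2-\frac{|w|^{p+1}}{p+1}\Big)(1-|y|^2)^\alpha dy .$$
For fixed $s$ this is continuous on the set of clean vertices. The monotonicity formula of [AM], see also [MZ1], states that for clean $X$ and $J=(s_1,s_2)$,
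$$E_X(s_1)-E_X(s_2)=2\alpha\,\mathcal W_X(J),\qquad \mathcal W_X(J)\equiv\int_J\!\int_{B_1}w_s^2(1-|y|^2)^{\alpha-1}dy\,ds .\tag{2.2}$$
We also write $\theta_r(X)=E_X(-\log r)$, which is nondecreasing in $r$, and $\theta_0=\lim_{r\to0}\theta_r$. A change of variables gives
$$\mathcal W_X(J)=\int_{\{Y\in X+\mathcal C\,:\,-\log(t_X-t_Y)\in J\}}|\mathcal S_Xu|^2\,\tau(Y-X)^{2\alpha-2}\,dY .\tag{2.3}$$
The measure integrated here is invariant under Lorentz maps and under the scaling of (1.1).

Let $\mathbb H=\{z:\langle z,z\rangle=-1,\ z^0>0\}$ be hyperbolic space, with origin $o=(1,0)$. The function $b(z)=\log z^0$ satisfies $|\nabla b|<1$ and $|\Delta b|\le n$. Define
$$v_X(z,\sigma)=e^{-\gamma\sigma}u(X-e^{-\sigma}z),\qquad \tilde v_X(z,s)=v_X(z,s+b(z)).$$
We call $s=\sigma-b(z)$ the *time* of $(z,\sigma)$. Equation (1.1) becomes $v_{\sigma\sigma}+2\alpha v_\sigma-\Delta v+mv=f(v)$, and hence
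$$(1-|\nabla b|^2)\tilde v_{ss}+2\nabla b\cdot\nabla\tilde v_s+(\Delta b+2\alpha)\tilde v_s-\Delta\tilde v+m\tilde v=f(\tilde v).\tag{2.4}$$
Put
$$a(V,V')=\int_{\mathbb H}\nabla V\cdot\nabla V'+mVV',\qquad I(V)=\tfrac12a(V,V)-\tfrac1{p+1}\int_{\mathbb H}|V|^{p+1}.$$
The spectrum of $-\Delta$ starts at $(n-1)^2/4=\alpha^2-m$. Therefore $a$ defines an equivalent norm on $H^1(\mathbb H)$.

With $z=z^0(1,-y)$ we have $\tilde v=(1-|y|^2)^{\gamma/2}w$ and $dz=(1-|y|^2)^{-(n+1)/2}dy$. An integration by parts gives
$$a(\tilde v,\tilde v)=\int_{B_1}\big(|\nabla w|^2-(y\cdot\nabla w)^2+\gamma(\gamma+1)w^2\big)(1-|y|^2)^\alpha dy .\tag{2.5}$$
For smooth $w$ the boundary term vanishes because $\alpha>0$, and the case $w\in H^1(B_1)$ follows by density. Thus
$$E_X(s)=I(\tilde v(s))+\tfrac12\int_{\mathbb H}(1-|\nabla b|^2)\tilde v_s^2,\qquad\mathcal W_X(J)=\int_J\!\int_{\mathbb H}\tilde v_s^2 .$$
For clean $X$ and bounded $J$ we therefore have $\tilde v\in H^1(\mathbb H\times J)$. This space embeds in $L^2\cap L^q$, and locally compactly in $L^{p+1}$. If $\phi\in H^1(\mathbb H\times J)$ vanishes near the ends of $J$, then (2.4) gives
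$$\Big|\int_J\Big(a(\tilde v,\phi)-\int_{\mathbb H}f(\tilde v)\phi\Big)ds\Big|\le C(n,p)\,\mathcal W_X(J)^{1/2}\|\phi\|_{H^1(\mathbb H\times J)} .\tag{2.6}$$

Let $J_s=(s-1,s+1)$. We denote by $\psi$ the translate to $J_s$ of a fixed function in $C_c^\infty(-1,1)$ which is positive on $[-\frac12,\frac12]$ and has $\int\psi^2=1$.

**Lemma 2.1 (A Priori Bounds).** *If $X$ is clean then $E_X\ge0$, and with $C=C(n,p)$,*
$$\|\tilde v_X\|^2_{H^1(\mathbb H\times(s-\frac12,s+\frac12))}\le CE_X(s-1),\tag{2.7}$$
$$\Big|E_X(s)-c_p\iint\psi^2|\tilde v_X|^{p+1}\Big|\le C\big(E_X(s-1)\,\mathcal W_X(J_s)\big)^{1/2}.\tag{2.8}$$

*Proof.* If $X\in\mathcal D$, then $\int_{B_1}|w|^{p+1}=O(e^{-(2\alpha+1)s})$, so monotonicity gives $E_X\ge0$. For clean $X\in\Gamma$ we approximate by $X-(\epsilon,0)$.

Let $A^2=\int\psi^2a(\tilde v,\tilde v)$, $P=\iint\psi^2|\tilde v|^{p+1}$ and $\omega^2=\mathcal W_X(J_s)$. Then $\omega^2\le CE_X(s-1)$. Taking $\phi=\psi^2\tilde v$ in (2.6) gives $|A^2-P|\le C\omega(A+\omega)$. By (2.2),
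$$\big|E_X(s)-\tfrac12A^2+\tfrac1{p+1}P\big|\le C\omega^2 .$$
Since $c_p>0$, these imply $A^2\le CE_X(s-1)$, and both estimates follow. $\square$

The energy is bounded in terms of the initial data. We fix $\Lambda$ so that the right side of (2.7) is at most $\Lambda^2$. Restricting (2.7) to $|y|\le\frac13$ shows that, whenever $X=Y+(4h,0)\in\mathcal D$,
$$h^{2\alpha}\int_{B_h(Y)}|\partial u|^2+h^{-2}u^2\le C(n,p)\,\theta_{12h}(X).\tag{2.9}$$

### 2.2. Solitons

A *soliton* is a solution $V\in H^1(\mathbb H)$ of $-\Delta V+mV=f(V)$. It corresponds to the homogeneous solution $U_V(-\tau z)=\tau^{-\gamma}V(z)$ of (1.1) in $\mathcal C$. Since $p$ is Sobolev subcritical, elliptic estimates show that $V$ is $C^2$ and tends to zero at infinity. Also $I(V)=c_p\int|V|^{p+1}$.

The solution $U_d$ corresponds to
$$Q_z=\kappa\cosh^{-\gamma}\operatorname{dist}(z,\cdot),\qquad z=(1,d)/\sqrt{1-|d|^2}.$$
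We put $\theta_*=I(Q_z)>0$ and
$$L(V)=\{\xi\in\mathbb R^{1+n}:\xi\cdot\partial U_V\equiv0\}.$$
Thus $L(\pm Q_z)=\{\xi:\langle\xi,z\rangle=0\}$.

**Lemma 2.2.** *Let $V\neq0$ be a soliton. Then:*

1. *$I(V)\ge\theta_*$.*
2. *$L(V)$ contains no nonzero null or timelike vector.*
3. *Either $V=\pm Q_z$ for some $z$, or $\dim L(V)\le n-2$.*

*Proof.* (1) In the upper half-space model write $V=x_n^\gamma g$. Then
$$a(V,V)=\int|\nabla g|^2x_n^{2\alpha+1}dx,\qquad\int_{\mathbb H}|V|^{p+1}=\int|g|^{p+1}x_n^{2\alpha+1}dx .$$
Here $p+1=\frac{2N}{N-2}$ with $N=n+2\alpha+1=2\gamma+2$. By [CR, Theorem 1.3], the best constant in the Sobolev inequality between these two weighted integrals is attained by $g=(1+|x|^2)^{1-N/2}$. This function corresponds to a multiple of some $Q_z$. Since $a(V,V)=\int|V|^{p+1}$ for every soliton, we get $\|V\|_{p+1}\ge\|Q_z\|_{p+1}$.

(2) Suppose $\xi\in L(V)$ is such a vector. We may take it past directed. For $Y\in\mathcal C$ the ray $Y+\lambda\xi$, $\lambda\ge0$, stays in $\mathcal C$, and $\tau\to\infty$ along it. Since $V$ is bounded, $U_V(Y)=0$. This contradicts $V\ne0$.

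(3) Suppose $\dim L(V)\ge n-1$. By (2), after a Lorentz map $U_V$ depends only on $(t,x_1)$. The restriction $g$ of $V$ to the geodesic in the $(t,x_1)$-plane then solves $g''-\gamma^2g+f(g)=0$, and tends to zero at $\pm\infty$. By the first integral, $g$ is a translate of $\pm\kappa\cosh^{-\gamma}$. Hence $U_V=\pm U_d$ for some $d$. $\square$

Summing the local Sobolev inequality over a cover by unit balls gives the inequality of P.-L. Lions,
$$\int_{\mathbb H\times J_s}|g|^{p+1}\le C\sup_z\|g\|^{p-1}_{L^{p+1}(B_1(z)\times J_s)}\|g\|^2_{H^1(\mathbb H\times J_s)} .\tag{2.10}$$
Let $M_V(z)=\int_{B_1(z)}|V|^{p+1}$. By (2.10) there is $c_0(n,p)>0$ such that $\sup M_V>2c_0$ for every nonzero soliton. Moreover, there is $R_0\ge1$ such that for solitons with $\|V\|_{H^1}\le\Lambda$,
$$M_V(o)\ge c_0\quad\Longrightarrow\quad M_V(z)\ge2c_0\ \text{ for some }z\in B_{R_0}(o).\tag{2.11}$$
Otherwise a limit of counterexamples would be a nonzero soliton with $\sup M_V\le2c_0$.

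**Definition 2.3.** A pair $(z,\sigma)$ is a *peak* of $X$ if $\int_{\sigma-1/2}^{\sigma+1/2}\int_{B_1(z)}|v_X|^{p+1}\ge c_0$.

### 2.3. Compactness and Cone Splitting

A sequence $(X_i,s_i)$, with $X_i\in\Gamma$ clean, is *pinched* if $s_i\to\infty$ and $\mathcal W_{X_i}((s_i-L,s_i+L))\to0$ for every $L$. Given Lorentz maps $g_i$, which we call *frames*, put $\sigma_i=s_i+b(g_io)$ and
$$u_i(Y)=e^{-\gamma\sigma_i}u(X_i+e^{-\sigma_i}g_iY),\qquad\tilde v_i(z,s)=\tilde v_{X_i}(g_iz,s_i+s).$$
We pass to subsequences without further mention.

**Lemma 2.4 (Compactness).** *Let $(X_i,s_i)$ be pinched.*

1. *For any frames there is a soliton $V$ with $\|V\|_{H^1}\le\Lambda$ such that $\tilde v_i\to V$ on $\mathbb H\times\mathbb R$ and $u_i\to U_V$ on $\mathcal C$. The convergence is weak in $H^1_{loc}$ and strong in $L^{p+1}_{loc}$.*
2. *If $V\ne0$, then $\liminf E_{X_i}(s_i)\ge\theta_*$. For some fixed $z$ and all large $i$, $X_i$ has a peak with position $g_iz$ and time $s_i$.*
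3. *If $\liminf E_{X_i}(s_i)>0$, the frames can be chosen so that $V\ne0$.*

*Proof.* By (2.7), $\tilde v_i$ converges in the stated sense. The limit is independent of $s$, and it is a soliton by (2.6). Moreover,
$$e^{-\gamma\sigma}u_i(-e^{-\sigma}z)=\tilde v_i(z,\sigma-b_i(z)),$$
where $b_i=b\circ g_i-b(g_io)$ is $1$-Lipschitz and vanishes at $o$. This proves (1). For (2), use (2.8) and Lemma 2.2(1), and choose $z$ with $M_V(z)>2c_0$. Part (3) follows from (2.8) and (2.10). $\square$

**Lemma 2.5 (Cone Splitting).** *Let $(X_i,s_i)$ and $(X_i',s_i)$ be pinched, with limits $V$ and $V'$ in the same frames. If $e^{\sigma_i}g_i^{-1}(X_i'-X_i)\to\xi$, then $V'=V$ and $\xi\in L(V)$.*

*Proof.* We have $U_{V'}(Y)=U_V(Y+\xi)$ wherever both sides are defined. For $Y\in\mathcal C$ and all large $\lambda$, homogeneity gives
$$U_{V'}(Y)=\lambda^\gamma U_V(\lambda Y+\xi)=U_V(Y+\xi/\lambda).$$
The right side is thus independent of $\lambda$, which proves both claims. $\square$

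### 2.4. The Rectifiable-Reifenberg Theorems

For a measure $\mu$ on $\mathbb R^{1+n}$ let
$$D^k_\mu(X,r)=\inf_Lr^{-k-2}\int_{B_r(X)}\operatorname{dist}(Y,L)^2d\mu(Y),$$
where $L$ runs over affine $k$-planes.

**Theorem 2.6 ([NV, Theorems 3.3 and 3.4]).** *Let $k\ge1$. There are $\epsilon_0(n),C_0(n)>0$ with the following property. Let $\mu$ be either $\sum r_j^k\delta_{X_j}$, for disjoint balls $B_{r_j}(X_j)\subset B_2$, or $\mathcal H^k|_F$, for a measurable set $F\subset B_2$. Suppose that*
$$\int_{B_r(Z)}\int_0^rD^k_\mu(X,h)\frac{dh}h\,d\mu(X)\le\epsilon_0r^k\quad\text{for all }B_r(Z)\subset B_2 .$$
*Then $\mu(B_1)\le C_0$ in the first case, and $F\cap B_1$ is $k$-rectifiable in the second.*

## 3. Nondegeneracy and $\epsilon$-Regularity

### 3.1. The Lower Bound on the Density

**Theorem 3.1 (Nondegeneracy).** *Every $X\in\Gamma$ is clean and satisfies $\theta_0(X)\ge\theta_*$.*

*Proof.* We may enlarge $R$ during this proof.

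*Step 1: noncharacteristic points.* Let $X=(T(x_0),x_0)$ satisfy (1.2). The sequence $(X,s_i)$ is pinched whenever $s_i\to\infty$. By Lemma 2.4 it is therefore enough to exclude $\theta_0(X)=0$.

Suppose $\theta_0(X)=0$. By continuity and monotonicity, $\theta_h(X')\to0$ as $h\to0$ and $X'\to X$ in $\mathcal D$. Choose $c>0$ with $\delta(1+2c)<1$, and consider the slab
$$r\le T(x_0)-t\le(1+c)r,\qquad|x-x_0|\le(1+2c)r .$$
It is covered by $C(\delta)$ balls of radius comparable to $r$ to which (2.9) applies. For small $r$, some time slice of the slab then satisfies the hypothesis of (2.1) with radius $(1+2c)r$. This gives $T(x_0)\ge T(x_0)+cr$, a contradiction.

*Step 2: clean points.* Let $X=(T(x_0),x_0)$ be clean, and let $x_\delta$ minimize $T(x)+\delta|x-x_0|$. By the triangle inequality, $x_\delta$ is noncharacteristic. These points stay bounded as $\delta\to1$. Any limit point $x$ satisfies $T(x)+|x-x_0|\le T(x_0)$, so $x=x_0$. Continuity of $\theta_r$ and Step 1 give $\theta_r(X)\ge\theta_*$ for every $r$.

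*Step 3: all points are clean.* Suppose $X'\in\Gamma$ is not clean. Let $X$ be a point of $\Gamma\cap(X'+\overline{\mathcal C})$ with least $t$-coordinate. Then $X$ is clean, and $\nu=X'-X$ is a nonzero future null vector.

Take $s_i\to\infty$, and frames in which $(X,s_i)$ has a limit $V\ne0$. Put $\nu_i=e^{\sigma_i}g_i^{-1}\nu$. Since $\|g_i\|\le2e^{b(g_io)}$, we have $|\nu_i|\ge\frac12e^{s_i}|\nu|\to\infty$. Let $\hat\nu=\lim\nu_i/|\nu_i|$. By Lemma 2.2(2), there is a ball $B\Subset\mathcal C$ on which $\hat\nu\cdot\partial U_V\not\equiv0$. On $B$ the quantity $\tau(Y-\nu_i)^2=\tau(Y)^2+2\langle Y,\nu_i\rangle$ is comparable to $|\nu_i|$. By weak lower semicontinuity,
$$\int_B|\mathcal S_0u_i-\nu_i\cdot\partial u_i|^2\,\tau(Y-\nu_i)^{2\alpha-2}dY\ge c|\nu_i|^{\alpha+1}\to\infty .$$
By invariance, the left side is at most the integral in (2.3) for the vertex $X'$, taken over $(X'+\mathcal C)\cap\{t>0\}$. That integral is finite, by (2.2) at the vertices $X'-(\epsilon,0)$ and Fatou's lemma. This is a contradiction. $\square$

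### 3.2. The $\epsilon$-Regularity Theorem

**Theorem 3.2 ($\epsilon$-Regularity).** *There is $\epsilon_1>0$ with the following property. Let $X\in\Gamma$ with $|x_X|\le R$. Suppose that for some $z\in\mathbb H$, some sign and some $s\ge s_*+2$,*
$$\|\tilde v_X\mp Q_z\|_{L^{p+1}(\mathbb H\times J_s)}<\epsilon_1,\qquad\mathcal W_X(J_s)<\epsilon_1 .$$
*Then $x_X$ is regular.*

*Proof.* We may assume that $\tilde v_X$ is close to $+Q_z$.

*Step 1: the linearization.* Let $Q=Q_o$, and consider the eigenvalue problem $a(g,\cdot)=\lambda\int Q^{p-1}g\,\cdot$. By (2.5), it is solved by $g=QP(y)$, where $P$ is an orthogonal polynomial of degree $j$ for the weight $(1-|y|^2)^\alpha$. The eigenvalue is
$$\lambda_j=\frac{(j+\gamma)(j+\gamma+1)}{\gamma(\gamma+1)} .$$
These eigenfunctions are complete, because polynomials are dense in the weighted $L^2$ space. We have $\lambda_0=1$, $\lambda_1=p$ and $\lambda_2>p$. The eigenspace of $\lambda_1$ is the tangent space of the family $\{Q_z\}$. By isometry the same holds at each $Q_z$.

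Write $g=g_0+g_1+g_+$ for the components with $j=0$, $j=1$ and $j\ge2$, and put $g^*=g-2g_0$. The maps $g\mapsto g_0,g_1$ are bounded from $L^2$ to $H^1$, and
$$a(g,g^*)-p\int Q^{p-1}gg^*\ge c\|g\|^2_{H^1}-C\|g_1\|^2_{H^1}.\tag{3.1}$$

*Step 2: one time window.* Suppose that
$$\|\tilde v-Q_z\|_{L^{p+1}(\mathbb H\times J_s)}<\epsilon_2,\tag{3.2}$$
where $\epsilon_2(n,p)$ is small. Put $\omega^2=\mathcal W_X(J_s)$ and $\bar v=\int\psi^2\tilde v\,ds$.

The function $z'\mapsto\int Q_zQ_{z'}^p$ has a strict maximum at $z$ by Hölder's inequality, and it vanishes at infinity. Hence $\int\bar vQ_{z'}^p=a(\bar v,Q_{z'})$ attains its maximum at a point $z_s$ close to $z$. Set $Q=Q_{z_s}$ and $g=\tilde v-Q$. Then $\int\psi^2g_1\,ds=0$, and $\|g\|_{L^{p+1}(\mathbb H\times J_s)}=o(1)$ as $\epsilon_2\to0$.

Let $A^2=\int\psi^2\|g\|^2_{H^1(\mathbb H)}ds$. The oscillation of $g$ in $L^2(\mathbb H)$ over $J_s$ is at most $C\omega$. Therefore $\|g_1\|_{H^1}\le C\omega$ on $J_s$. For the same reason, $\psi g$, $\psi g^*$ and $\psi^2g^*$ have norm at most $C(A+\omega)$ in $H^1(\mathbb H\times J_s)$.

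The remainder $\mathcal R=f(Q+g)-f(Q)-pQ^{p-1}g$ is bounded by $C|g|^p$ if $p\le2$, and by $C(Q^{p-2}g^2+|g|^p)$ if $p>2$. In both cases
$$\iint\psi^2|\mathcal R||g^*|\le o(1)\|\psi g\|_{p+1}\|\psi g^*\|_{p+1}\le o(1)(A+\omega)^2 .$$
Now take $\phi=\psi^2g^*$ in (2.6) and use (3.1). This gives $cA^2\le C\omega(A+\omega)+o(1)(A+\omega)^2$, so
$$A\le C\omega .\tag{3.3}$$

Convexity of $|\cdot|^{p+1}$ gives $I(Q+g)\le\theta_*+\frac12a(g,g)$. Thus $E_X(s-1)\le\theta_*+C\omega^2$. Put $\Phi(s)=\mathcal W_X((s,\infty))$. Since $\theta_0(X)\ge\theta_*$, we obtain
$$\Phi(s-1)\le C(n,p)\big(\Phi(s-1)-\Phi(s+1)\big).\tag{3.4}$$

*Step 3: iteration.* Under the hypotheses of the theorem, (3.4) gives $\Phi(s-1)\le C\epsilon_1$. By (3.3),
$$\|g\|_{L^2(\mathbb H)}\le C\Phi(s-1)^{1/2}\quad\text{on }(s-1,s+2).$$
Interpolate this with the $L^q$ bound from (2.7). If $\epsilon_1$ is small, we get (3.2) on $J_{s+1}$, with center $z_s$. Since $\Phi$ is nonincreasing, the same argument gives (3.2) on every $J_{s+j}$.

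By (3.4), $\Phi(s+j)\le Ce^{-2\beta j}$ for some $\beta(n,p)\in(0,1)$. The $L^2$ bound then gives $\operatorname{dist}(z_{s+j},z_{s+j+1})\le Ce^{-\beta j}$. So the centers converge to a point $z(X)$. By (3.3), $\tilde v_X\to Q_{z(X)}$ in $H^1$ on unit time windows, at the rate $e^{-\beta j}$.

*Step 4: the surface.* The hypotheses are open in $X\in\Gamma$. So Step 3 holds uniformly in a neighborhood, with $z(X)$ bounded. Take $X,X'$ in this neighborhood with $r=|X-X'|$ small. Put $\xi=(X'-X)/r$ and $u_r=r^\gamma u(X+r\,\cdot)$. On the unit ball $B$ centered at $(-10,0)$, (1.3) and (2.3) give $\|\xi\cdot\partial u_r\|_{L^2(B)}\le Cr^\beta$. We also have
$$\|u_r-\kappa\langle\cdot,z(X)\rangle^{-\gamma}\|_{H^1(B)}\le Cr^\beta .$$
Hence $|\langle X'-X,z(X)\rangle|\le Cr^{1+\beta}$. This says that $T$ is $C^{1,\beta}$ and that $(1,\nabla T)$ is parallel to $z(X)$, which proves the theorem. $\square$

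## 4. The $L^2$-Best Approximation Theorem

Fix $\delta<1$, and let $\Sigma_\delta\subset\Gamma$ be the graph of $T$ over $S_\delta\cap\overline B_R$. Constants may now depend on $\delta$.

For $X\in\Sigma_\delta$, the part of $X+\overline{\mathcal C}$ at depth comparable to $r$ is covered by $C(\delta)$ balls of radius comparable to $r$ to which (2.9) applies. By Sobolev's inequality, $\int_{J_s}\int_{B_1}|w|^{p+1}dy\le C$, with no weight. Since $|\tilde v|^{p+1}dz=|w|^{p+1}(1-|y|^2)^\alpha dy$, we get
$$\int_{J_s}\int_{\mathbb H\setminus B_L(o)}|\tilde v_X|^{p+1}\le Ce^{-2\alpha L}.\tag{4.1}$$

**Lemma 4.1.** *Let $(X_i,s_i)$ be pinched, with $X_i\in\Sigma_\delta$. Let $V$ be its limit in the frames $g_i=\mathrm{id}$. Then $E_{X_i}(s_i)\to I(V)$ and $\dim L(V)\le k$.*

*Proof.* By (4.1), $\tilde v_i\to V$ in $L^{p+1}(\mathbb H\times J_0)$. So (2.8) gives the first claim, and $V\ne0$ by Theorem 3.1. Theorem 3.2 excludes $V=\pm Q_z$. Now apply Lemma 2.2(3). $\square$

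**Theorem 4.2 ($L^2$-Best Approximation).** *There are constants $K,C$ such that the following holds, with*
$$W_r(X)=\theta_{Kr}(X)-\theta_{r/K}(X).$$
*If $X\in\Sigma_\delta$, $r\le K^{-2}$ and $W_r(X)\le1/K$, then every finite measure $\mu$ on $\Gamma$ satisfies*
$$D^k_\mu(X,r)\le Cr^{-k}\int_{B_r(X)}W_r\,d\mu .$$

*Proof.* Let $K$ be large and $h=K^{1/2}r$. Define a region and a quadratic form by
$$A=X+\{h\le-t\le2h,\ |x|\le-t-4r\},\qquad\mathcal B(\xi)=h^{2\alpha}\int_A|\xi\cdot\partial u|^2 .$$

We claim that, for $K$ large, the third largest eigenvalue of $\mathcal B$ is at least $1/K$. If not, take counterexamples with $K_i\to\infty$. The sequence $(X_i,-\log h_i)$ is pinched, and the rescaled regions exhaust $\mathcal C\cap\{1\le-t\le2\}$. Each form $\mathcal B_i$ is at most $|\xi|^2/K_i$ on a subspace of dimension $n-1$. By lower semicontinuity and homogeneity, the limit of these subspaces lies in $L(V)$. This contradicts Lemma 4.1.

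Let $L$ be spanned by the eigenvectors of the $k$ smallest eigenvalues. Then $\operatorname{dist}(\xi,L)^2\le K\mathcal B(\xi)$. For $X'\in\Gamma\cap B_r(X)$, the region $A$ lies in $X'+\mathcal C$ at depths between $r$ and $Kr$, and $2r\le\tau(\cdot-X')\le Kr$ on $A$. So (1.3) and (2.3) give
$$\operatorname{dist}(X'-X'',L)^2\le Cr^2\big(W_r(X')+W_r(X'')\big)\quad\text{for }X',X''\in\Gamma\cap B_r(X).$$
Choose $X''$ so that $W_r(X'')$ is at most the $\mu$-average of $W_r$ on $B_r(X)$, and integrate in $X'$. $\square$

**Proposition 4.3 (Packing Estimate).** *There are $\eta_1>0$ and $C_1=C_1(n)$ with the following property. Let $B_{r_j}(X_j)$ be finitely many disjoint balls, whose centers belong to $\Sigma_\delta$ and lie in a ball of radius $\ell\le K^{-2}/4$. Suppose that $r_j\le\ell$ and*
$$\theta_{4K\ell}(X_j)-\theta_{r_j/K}(X_j)\le\eta_1 .$$
*Then $\sum r_j^k\le C_1\ell^k$.*

*Proof.* Take $\eta_1\le1/K$. Suppose first that $k=0$ and that there are two centers. Apply Theorem 4.2 to two unit masses at these centers, with $r$ equal to twice their distance. This gives $\frac18\le2C\eta_1$, which is false for small $\eta_1$.

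Let $k\ge1$, and put $\mu_h=\sum_{r_j\le h}r_j^k\delta_{X_j}$. We prove that
$$\mu_\varrho(B_\varrho(Y))\le C_0\varrho^k\quad\text{for all }Y\text{ and all }\varrho=2^{-i}\ell,\ i\ge0 .$$
This is trivial for small $\varrho$. Assume it holds at all such scales below $\varrho$. Let $\mu=\mu_\varrho|_{B_\varrho(Y)}$, and let $\mu'_h$ be the part of $\mu$ with $r_j\le h$. Then
$$\mu'_h(B_h(Z))\le C(n)h^k\quad\text{for all }Z\text{ and all }h\le4\varrho .\tag{4.2}$$
Indeed, the atoms with $r_j\le h/16$ are controlled by the inductive hypothesis and a covering. By disjointness there are at most $C(n)$ others.

If $h<r_j$, then $D^k_\mu(X_j,h)=0$. If $h\ge r_j$, disjointness gives $\mu=\mu'_h$ on $B_h(X_j)$. So for $h\le r\le2\varrho$, Theorem 4.2, Fubini's theorem and (4.2) yield
$$\int_{B_r(Z)}D^k_\mu(X,h)\,d\mu\le C\int_{B_{2r}(Z)}W_h\,d\mu'_h .\tag{4.3}$$
Also $\int_{r_j}^{4\ell}W_h(X_j)\frac{dh}h\le2\eta_1\log K$. Integrating (4.3) against $dh/h$ and using (4.2) again gives the bound $C\eta_1r^k$. For small $\eta_1$, Theorem 2.6 applied in $B_{2\varrho}(Y)$ completes the induction. $\square$

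## 5. The Inductive Covering Lemmas

### 5.1. Covering the Noncharacteristic Points

Points $X_0,\dots,X_k$ are *$h$-independent* if each has distance at least $h$ from the affine span of the preceding ones. The next lemma says that independent points of high energy force all nearby points of $\Sigma_\delta$ to have high energy.

**Lemma 5.1.** *Given $\rho,\lambda\in(0,1)$ there is $\eta>0$ with the following property. Let $r\le\eta^2$ and $\bar\theta\in\mathbb R$, and let $X,X_0,\dots,X_k\in\Sigma_\delta$ lie in a ball of radius $2r$. Suppose that the $X_j$ are $\rho r$-independent and*
$$\bar\theta-\eta\le\theta_{\eta r}(X_j)\le\theta_{r/\eta}(X_j)\le\bar\theta .$$
*Then $\theta_{\lambda r}(X)\ge\bar\theta-\eta_1$.*

*Proof.* Take counterexamples $X_i,X_{j,i},r_i,\bar\theta_i$ with $\eta_i\to0$. Rescale by $r_i$ around $X_{0,i}$. The rescaled surfaces converge to the graph of a $1$-Lipschitz function. The open region $\Omega$ below this graph contains $\{t<-\delta|x|\}$. By (2.9), the rescaled solutions converge to a solution $U$ on $\Omega$, weakly in $H^1_{loc}$ and strongly in $L^{p+1}_{loc}$. The left side of (2.9) remains bounded for $U$.

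By Lemmas 4.1 and 2.5, we have $U=U_V$ on $\mathcal C$, where $I(V)=\lim\bar\theta_i$ and $\dim L(V)=k$.

*Step 1: the symmetries extend to $\Omega$.* Let $\xi\in L(V)$ and $c>0$, and put $U'(Y)=c^\gamma U(cY+\xi)$. We claim that $g=U-U'$ vanishes on the common domain.

We know that $g=0$ on some cone $P_0+\mathcal C$. Let $P$ be any point of the common domain. On $P+\mathcal C$ we have $(\partial_t^2-\Delta)g=\mathcal Vg$, where
$$|\mathcal V|\le p\big(|U|^{p-1}+|U'|^{p-1}\big)\mathbf 1_{\mathcal L},\qquad\mathcal L=(P+\mathcal C)\setminus(P_0+\mathcal C).$$
Let $A_h=(P+\mathcal C)\cap\{h\le-t\le2h\}$, with $h$ large. The domains of $U$ and $U'$ both contain a translate of $\{t<-\delta|x|\}$. So (2.9) and Sobolev's inequality give
$$\|\partial U\|_{L^2(A_h)}+h^{-1}\|U\|_{L^2(A_h)}+\|U\|_{L^q(A_h)}\le Ch^{-\alpha},$$
and likewise for $U'$. The layer $\mathcal L\cap A_h$ has volume at most $Ch^n$. Put $q_0=(p-1)(n+1)/2<q$. By Hölder's inequality,
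$$\int_{A_h}|\mathcal V|^{(n+1)/2}\le Ch^{-\alpha q_0+n(1-q_0/q)}=Ch^{-(1-q_0/q)} .$$
Summing over dyadic $h$ shows that $\mathcal V\in L^{(n+1)/2}(P+\mathcal C)$.

The retarded solution operator of the wave equation maps $L^{q'}(\mathbb R^{1+n})$ to $L^q(\mathbb R^{1+n})$ [St], and $\frac1{q'}-\frac1q=\frac2{n+1}$. By causality, this estimate localizes to $P+\mathcal C$. Let $\chi(t)$ be a standard cutoff, equal to $0$ for $t\le-2h$ and to $1$ for $t\ge-h$. Then $\chi g$ solves the same equation as $g$, up to an error supported in $A_h$. The error has $L^2$ norm $O(h^{-1-\alpha})$, and hence $L^{q'}$ norm $O(h^{-\alpha})$.

Split the time axis into finitely many intervals on which $\mathcal V$ has small $L^{(n+1)/2}$ norm, and absorb the term $\mathcal V\chi g$ on each in turn. We get $\|\chi g\|_{L^q(P+\mathcal C)}\le Ch^{-\alpha}$, with $C$ independent of $h$. Letting $h\to\infty$ proves the claim. In particular, $\mathcal S_0U=0$ and $\xi\cdot\partial U=0$ on all of $\Omega$.

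*Step 2: conclusion.* Let $Z$ be the limit of the rescaled points $X_i$.

Suppose $Z\in L(V)$. Then $U(Z+\cdot)=U_V$ on $\mathcal C$. Hence $\tilde v_{X_i}(\cdot,\cdot-\log r_i)\to V$ on bounded time windows, weakly in $H^1$ and, by (4.1), strongly in $L^{p+1}$. Monotonicity and lower semicontinuity give $\liminf\theta_{\lambda r_i}(X_i)\ge I(V)$. This contradicts the choice of $X_i$.

Suppose $Z\notin L(V)$. The energy is bounded and monotone. So for each $l$, the pigeonhole principle gives $c_l\le1/l$ such that
$$\theta_{lc_lr_i}(X_i)-\theta_{c_lr_i/l}(X_i)\le1/l$$
for infinitely many $i$. Choose $i=i(l)$ large enough among these. Then $(X_i,-\log(c_lr_i))$ is pinched, and its limit $U_{V'}$ is also the distributional limit of $U^l=c_l^\gamma U(Z+c_l\,\cdot)$ on $\mathcal C$.

By Step 1, $U^l$ is invariant under $L(V)$, and $Z\cdot\partial U^l=-c_l\,\mathcal S_0U^l\to0$. Thus $\dim L(V')\ge k+1$, which contradicts Lemma 4.1. $\square$

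**Lemma 5.2 (Covering with Energy Drop).** *There are $\eta,c,C>0$ with the following property. Let $A\subset\Sigma_\delta$ have diameter at most $\ell_0\le r_*$, and suppose $\theta_{\ell_0}\le\bar\theta$ on $A$. Then for each $r\le\ell_0$ we can write $A$ as a finite union of sets $A_j$, with $\operatorname{diam}A_j\le r_j$ and $cr\le r_j\le\ell_0$, such that:*

1. *$\sum r_j^k\le C\ell_0^k$.*
2. *For each $j$, either $r_j\le r$, or $\theta_{r_j}\le\bar\theta-\eta$ on $A_j$.*

*Proof.* A number $\rho=\rho(n)\le\frac12$ will be chosen below. Take $\eta\le\min(\eta_1,1/(4K))$ from Lemma 5.1, with $\lambda=\rho/(4K)$.

Splitting sets into boundedly many pieces only changes $c$ and $C$. So we may assume that $\operatorname{diam}A<\ell_1\equiv\eta^2\ell_0$ and that $r=\rho^N\ell_1$ for an integer $N\ge0$. Below, $\ell$ and $\ell'$ range over $\ell_1,\rho\ell_1,\dots,r$. Put
$$H_\ell=\{X\in A:\theta_{\eta\ell}(X)\ge\bar\theta-\eta\}.$$
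These sets shrink as $\ell$ decreases. If $H_{\ell_1}=\emptyset$, we split $A$ into pieces of diameter at most $\eta\ell_1$ and are done. So assume $H_{\ell_1}\ne\emptyset$.

Call $X\in H_\ell$ *thin at scale $\ell$* if $H_\ell\cap B_{2\ell}(X)$ does not contain $k+1$ points which are $\rho\ell$-independent. In that case this set lies within $\rho\ell$ of a $(k-1)$-plane. There are no thin points if $k=0$. Let $T_\ell$ be a maximal $\ell$-separated set of points thin at scale $\ell$.

*Step 1: counting thin points.* Put
$$M=\sup_{Y,\ell}\ \ell^{-k}\sum_{\ell'\le\ell}(\ell')^k\,\#\big(T_{\ell'}\cap B_\ell(Y)\big).$$
This is finite, since there are finitely many scales. Fix $Y$ and $\ell$. From the balls $B_{\ell'}(X)$ counted in the sum, select a maximal disjoint family, taking larger balls first. By Proposition 4.3, the selected radii satisfy $\sum(\ell')^k\le C_1\ell^k$.

Assign each counted ball to a selected ball $B_{\ell'}(X)$ which meets it and is at least as large. At most $C(n)$ of the balls assigned to $B_{\ell'}(X)$ have radius $\ell'$. The smaller ones have their centers in $H_{\ell'}\cap B_{2\ell'}(X)$, which is covered by $C(n)\rho^{1-k}$ balls of radius $\rho\ell'$. Therefore $M\le C(n)(1+\rho M)$. We fix $\rho$ so small that this gives $M\le C(n)$.

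*Step 2: stopping scales.* For $X\in A$, let $\ell_X$ be the least $\ell$ with $\operatorname{dist}(X,H_\ell)<\ell$. Let $N_\ell$ be a maximal $\ell$-separated subset of $A^\ell=\{X:\ell_X=\ell\}$. We claim that
$$\sum_\ell\ell^k\,\#N_\ell\le C\ell_1^k .\tag{5.1}$$
Step 1 controls the points of $N_\ell$ which lie within $\ell$ of a point thin at scale $\ell$. Every other $X\in N_\ell$ lies within $\ell$ of a point of $H_\ell$ which is not thin. For such $X$, Lemma 5.1 gives $\theta_{\lambda\ell}(X)\ge\bar\theta-\eta_1$.

Let $X\in N_\ell$ and $X'\in N_{\ell'}$, with $\ell'\le\rho^2\ell$. Then $\operatorname{dist}(X,H_{\rho\ell})\ge\rho\ell$ and $\operatorname{dist}(X',H_{\rho\ell})<\rho^2\ell$, so $|X-X'|\ge\rho\ell/2$. Hence the balls $B_{\rho\ell/4}(X)$ split into two disjoint families, according to the parity of the scale. Proposition 4.3 applied to each family proves (5.1).

The sets $A^\ell\cap B_\ell(X)$, $X\in N_\ell$, cover $A$. If $\ell>r$, they are disjoint from $H_{\rho\ell}$. Splitting each of them into boundedly many pieces of diameter at most $\eta\rho\ell$ finishes the proof. $\square$

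### 5.2. Covering in Moving Frames

We turn to general singular points, where (4.1) is not available. Put $L_0=1000R_0$.

**Lemma 5.3 (Slow Motion of Peaks).** *There is $\eta_0>0$ such that the following hold for $X\in\Gamma$.*

1. *Let $(z,\sigma)$ be a peak of $X$ with time $s\ge s_*+2/\eta_0$, and suppose $\mathcal W_X((s-1/\eta_0,\infty))\le\eta_0$. Then $X$ has a peak $(z',\sigma-L_0)$ with $\operatorname{dist}(z,z')\le R_0$.*
2. *Every peak $(z,\sigma)$ of $X$ whose time $s$ is large enough, depending on $X$, satisfies $\operatorname{dist}(z,o)\le s/100$.*

*Proof.* Counterexamples to (1) with $\eta_0\to0$ form a pinched sequence. In frames with $g_io=z_i$, the limit has $M_V(o)\ge c_0$. By (2.11) and strong local convergence, the required peak exists for large $i$.

For (2), fix $s_1$ such that (1) applies at all times $s\ge s_1$. Each application of (1) lowers the time by an amount between $999R_0$ and $1001R_0$. So any later peak can be traced back to a peak with time in $[s_1-1001R_0,s_1)$. The positions of these peaks form a bounded set, because $\tilde v_X$ is in $L^{p+1}$ on bounded time windows. Thus $\operatorname{dist}(z,o)\le C_X+s/999$. $\square$

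Let $\Sigma$ be the graph of $T$ over $S\cap\overline B_R$. For $s_0\ge s_*+2$, let $F(\eta,s_0)$ be the set of $X\in\Sigma$ with the following two properties:

- $\mathcal W_X((s_0,\infty))\le\eta$.
- Every peak of $X$ with time $s\ge s_0$ satisfies $\operatorname{dist}(z,o)\le s/100$.

For each $\eta>0$, the sets $F(\eta,s_0)$ with integer $s_0$ cover $\Sigma$. A *box* for $F=F(\eta,s_0)$ is a set
$$\mathbf B(X,z,\sigma)=X+e^{-\sigma}g(\overline B_1),\qquad go=z,$$
where $g$ is a Lorentz map, $X\in F$, and $(z,\sigma)$ is a peak of $X$ with time at least $2s_0+1/\eta$. The box does not depend on the choice of $g$. Its diameter is at most $2e^{-\sigma+\operatorname{dist}(z,o)}$.

**Lemma 5.4 (Covering by Boxes).** *There is $C_2=C_2(n,R_0)$ such that for each $L\ge L_0$ there is $\eta>0$ with the following property. For every $s_0$ and every box $\mathbf B(X,z,\sigma)$ for $F=F(\eta,s_0)$, the set $F\cap\mathbf B(X,z,\sigma)$ is covered by at most $C_2e^{(n-1)L}$ boxes $\mathbf B(X',z',\sigma+L)$ for $F$, with $\operatorname{dist}(z,z')\le R_0$.*

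*Proof.* Take counterexamples with $\eta_i\to0$, and frames with $g_io=z_i$. Let $s_i$ be the time of $(z_i,\sigma_i)$. Since $s_i\ge2s_{0,i}+1/\eta_i$, every sequence $(X_i',s_i')$ with $X_i'\in F_i$ and $s_i'\ge3s_i/4$ is pinched.

Let $V$ be the limit of $(X_i,s_i)$, so that $M_V(o)\ge c_0$. The sets
$$\tilde F_i=e^{\sigma_i}g_i^{-1}(F_i-X_i)\cap\overline B_1$$
converge in Hausdorff distance to a compact set $F_\infty$. By Lemma 2.5, $F_\infty\subset L(V)$.

We claim that $F_\infty$ lies in a subspace of dimension $n-1$. By Lemma 2.2(3), we need only treat the case $V=\pm Q_{z_*}$.

*Step 1: a second peak.* By Theorem 3.2, $\tilde v_i-V$ stays away from zero in $L^{p+1}(\mathbb H\times J_0)$. It tends to zero locally. By (2.10), $\tilde v_i$ therefore has a definite $L^{p+1}$ norm on unit balls going to infinity. Lemma 2.4, in frames centered at these balls, gives peaks $(z_i^0,\sigma_i^0)$ of $X_i$ with time $s_i$ and
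$$d_i\equiv\operatorname{dist}(z_i^0,z_i)\to\infty .$$
By the definition of $F_i$, we have $d_i\le s_i/50$.

*Step 2: matching the scales.* Put $G(z,\sigma)=\sigma-\sigma_i+\operatorname{dist}(z,z_i)$. Since $b$ is $1$-Lipschitz, $0\le G(z_i^0,\sigma_i^0)\le2d_i$. Apply Lemma 5.3(1) to the second peak repeatedly, and stop as soon as $G\le0$.

Each step lowers $G$ by an amount between $999R_0$ and $1001R_0$. So there are at most $1+2d_i/(999R_0)$ steps. For large $i$ the time drops by at most $3d_i\le s_i/4$ in total, so every step is allowed. The position moves by at most $d_i/2$.

We arrive at peaks $(\hat z_i,\hat\sigma_i)$ with times at least $3s_i/4$, such that
$$\hat d_i\equiv\operatorname{dist}(\hat z_i,z_i)\to\infty,\qquad\hat\sigma_i-\sigma_i=-\hat d_i+O(1).$$
Let $\hat V\ne0$ be the limit at these peaks, in frames with $\hat g_io=\hat z_i$.

*Step 3: the second constraint.* Up to spatial orthogonal maps on either side, $\hat g_i^{-1}g_i$ is a boost of rapidity $\hat d_i$. Consequently the maps $e^{\hat\sigma_i-\sigma_i}\hat g_i^{-1}g_i$ converge to a rank one map
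$$\xi\mapsto\langle\xi,\nu\rangle\nu',$$
where $\nu$ and $\nu'$ are nonzero null vectors. For $\xi\in F_\infty$, Lemma 2.5 in the frames $\hat g_i$ gives $\langle\xi,\nu\rangle\nu'\in L(\hat V)$. By Lemma 2.2(2), $\langle\xi,\nu\rangle=0$. We also have $\langle\xi,z_*\rangle=0$. Since $z_*$ and $\nu$ are linearly independent, the claim follows.

*Step 4: the cover.* By (2.11), choose $z'\in B_{R_0}(o)$ with $M_V(z')\ge2c_0$. For large $i$, the pair $(g_iz',\sigma_i+L)$ is a peak of every point of $F_i\cap\mathbf B(X_i,z_i,\sigma_i)$. Indeed, by Lemma 2.5 any sequence of such points has the same limit $V$. The time of this peak is at least $s_i$.

After rescaling, each of the corresponding boxes contains the Euclidean ball of radius $e^{-L-R_0}$ about its center. By the claim, for large $i$ a maximal $e^{-L-R_0}$-separated subset of $\tilde F_i$ has at most $C(n)e^{(n-1)(L+R_0)}$ points. This gives the required cover, contrary to assumption. $\square$

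## 6. Proof of Main Theorems

### 6.1. Proof of Theorem 1.2

The strict Lipschitz inequality says that all points of $\Gamma$ are clean, which is Theorem 3.1.

Fix $L\ge L_0$, and take $\eta$ from Lemma 5.4. By Theorem 3.1 and Lemma 2.4, each point of $F=F(\eta,s_0)$ has peaks at arbitrarily late times. It therefore lies in the interior of a box, and countably many boxes cover $F$.

Apply Lemma 5.4 repeatedly, starting from one such box $\mathbf B$. After $j$ steps, $F\cap\mathbf B$ is covered by $(C_2e^{(n-1)L})^j$ sets of diameter at most $C_{\mathbf B}e^{-j(L-R_0)}$. Taking countable unions over $\mathbf B$ and $s_0$, we get
$$\dim_H\Sigma\le\frac{(n-1)L+\log C_2}{L-R_0}.$$
Let $L\to\infty$, project to $\mathbb R^n$, and let $R\to\infty$. $\square$

### 6.2. Proof of Theorem 1.3

Split $\Sigma_\delta$ into finitely many sets of diameter at most $r_*$. Given $r\le r_*$, apply Lemma 5.2 to each. Apply it again to every resulting set with $r_j>r$, and continue. The energy bound drops by $\eta$ each time, so the process ends after a number of rounds independent of $r$.

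This covers $\Sigma_\delta$ by at most $Cr^{-k}$ sets of diameter at most $r$. Projecting to $\mathbb R^n$ gives the volume estimate. If $k=0$, it also shows that $\Sigma_\delta$ is finite.

For $k\ge1$, write $\Sigma_\delta$ as the union of the Borel sets
$$F_l=\{X\in\Sigma_\delta:\theta_{1/l}(X)-\theta_0(X)\le\eta_2\},\qquad l\ge1/r_*,$$
where $\eta_2\le\eta_1$ is small. Let $\mu=\mathcal H^k|_{F_l}$. Proposition 4.3, applied to equal radii tending to zero, gives $\mu(B_h(Z))\le C(n)h^k$ for all $Z$ and all small $h$. As in (4.3), for small $r$ we get
$$\int_{B_r(Z)}\int_0^rD^k_\mu(X,h)\frac{dh}h\,d\mu\le C\int_{B_{2r}(Z)}\int_0^rW_h\frac{dh}h\,d\mu\le C\eta_2r^k .$$
The constant does not depend on $l$. For small $\eta_2$, Theorem 2.6 shows that each $F_l$ is $k$-rectifiable. So is its projection. Taking countable unions over $l$ and $R$, and then over $\delta\to1$, finishes the proof. $\square$

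## 7. Sharpness of the Results

### 7.1. Characteristic Points

For every $p>1$ there are solutions on the line with a characteristic point [MZ5]. Regarded as functions of $(t,x_1)$ on $\mathbb R^{1+n}$, they have a hyperplane of characteristic points. So the dimension in Theorem 1.2 is attained.

### 7.2. Noncharacteristic Singular Points

Our exponent $p$ is also admissible in dimension two. We work there first, so that $\alpha=\gamma-\frac12$. Radial functions in $H^1(\mathbb H)$ are $O(e^{-\zeta/2})$, where $\zeta=\operatorname{dist}(\cdot,o)$, and so they embed compactly in $L^{p+1}$. As in [BS], the symmetric mountain pass theorem gives radial solitons of arbitrarily large energy. Fix one, $V$, with $I(V)>\theta_*$.

The radial equation for $V$ is an integrable perturbation of $V''+V'-mV=0$, whose solutions are spanned by $e^{-\gamma\zeta}$ and $e^{(\gamma-1)\zeta}$. Only the first of these is square integrable on $\mathbb H$. Hence $w=V\cosh^\gamma\zeta$, as a function of $\varrho=|y|$, has a finite limit at $\varrho=1$. Integrating its equation once gives
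$$\varrho(1-\varrho^2)|1-\varrho^2|^\alpha w'(\varrho)=\int_1^\varrho h\,|1-h^2|^\alpha\big(\gamma(\gamma+1)w-f(w)\big)(h)\,dh .$$
The constant of integration vanishes because $w$ is bounded. By contraction, this equation also has a solution on some interval $[1,1/\delta]$ with the same value at $\varrho=1$. The two one-sided derivatives at $1$ agree, so the extension is $C^1$.

Now write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{n-2}$. The function
$$u(t,x)=(1-t)^{-\gamma}w\big(|x'|/(1-t)\big)$$
is a $C^1$ weak solution of (1.1) on $\{0\le t<1-\delta|x'|\}$. Extend its initial data to $\mathbb R^n$. By finite speed of propagation, the maximal solution agrees with $u$ on this region. It blows up at $t=1$ on $\{x'=0\}$, with a profile different from every $\pm U_d$. Thus $S_\delta$ contains the $(n-2)$-plane $\{x'=0\}$, and Theorem 1.3 is sharp.

## References

[AM] C. Antonini, F. Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation, *Int. Math. Res. Not.* (2001).

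[BS] M. Bhakta, K. Sandeep, Poincaré–Sobolev equations in the hyperbolic space, *Calc. Var. PDE* 44 (2012).

[CF] L. Caffarelli, A. Friedman, The blow-up boundary for nonlinear wave equations, *Trans. Amer. Math. Soc.* 297 (1986).

[CMZ] T. Cazenave, Y. Martel, L. Zhao, Solutions with prescribed local blow-up surface for the nonlinear wave equation, *Adv. Nonlinear Stud.* 19 (2019).

[CN] J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, *Comm. Pure Appl. Math.* 66 (2013).

[CR] X. Cabré, X. Ros-Oton, Sobolev and isoperimetric inequalities with monomial weights, *J. Differential Equations* 255 (2013).

[GV] J. Ginibre, G. Velo, The global Cauchy problem for the nonlinear Klein–Gordon equation, *Math. Z.* 189 (1985).

[MZ1] F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation, *Amer. J. Math.* 125 (2003).

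[MZ2] F. Merle, H. Zaag, On growth rate near the blowup surface for semilinear wave equations, *Int. Math. Res. Not.* (2005).

[MZ3] F. Merle, H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, *J. Funct. Anal.* 253 (2007).

[MZ4] F. Merle, H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, *Comm. Math. Phys.* 282 (2008).

[MZ5] F. Merle, H. Zaag, Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension, *Amer. J. Math.* 134 (2012).

[MZ6] F. Merle, H. Zaag, Isolatedness of characteristic points at blowup for a 1-dimensional semilinear wave equation, *Duke Math. J.* 161 (2012).

[MZ7] F. Merle, H. Zaag, Blow-up behavior outside the origin for a semilinear wave equation in the radial case, *Bull. Sci. Math.* 135 (2011).

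[MZ8] F. Merle, H. Zaag, On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations, *Comm. Math. Phys.* 333 (2015).

[MZ9] F. Merle, H. Zaag, Dynamics near explicit stationary solutions in similarity variables for solutions of a semilinear wave equation in higher dimensions, *Trans. Amer. Math. Soc.* 368 (2016).

[MZ10] F. Merle, H. Zaag, Blowup solutions to the semilinear wave equation with a stylized pyramid as a blowup surface, *Comm. Pure Appl. Math.* 71 (2018).

[NV] A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, *Ann. of Math.* 185 (2017).

[St] R. Strichartz, A priori estimates for the wave equation and some applications, *J. Funct. Anal.* 5 (1970).
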